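\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\B{\mathbb{B}}
\newcommand\Gcal{\mathcal{G}}
\newcommand\Kcal{\mathcal{K}}
\newcommand\Ucal{\mathcal{U}}
\newcommand\bb{\mathrm{b}}
\newcommand\vt{\mathbf{t}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Arf}{Arf}

\title{Proper harmonic embeddings in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the knot types in $\R^4$ that are realized by proper harmonic embeddings of a given open Riemann surface. They are exactly the ribbon ones, whatever the complex structure. The same characterization holds for open Riemannian $n$-manifolds in $\R^{n+2}$. It follows that every open orientable Riemannian $3$-manifold embeds properly into $\R^5$ by harmonic functions, and this dimension is optimal.
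\end{abstract}

\keywords{Riemann surface, harmonic function, proper embedding, ribbon surface}
\subjclass[2020]{30F15, 31C12, 53C43, 57K45}
\maketitle

\section{Introduction and main results}

\noindent
A map from a Riemannian manifold into $\R^N$ is \emph{harmonic} when the Laplace--Beltrami operator $\Delta$ annihilates each of its components. On a surface this is a conformally invariant condition.

By a 1975 theorem of Greene and Wu \cite{GW}, harmonic functions suffice to embed any open Riemannian $n$-manifold properly into $\R^{2n+1}$. For open Riemann surfaces, Alarc\'on and L\'opez \cite{AL} lowered the target to $\R^4$. There the surface has codimension two and can be knotted, and their construction does not prescribe the knot type. In this paper we find all the knot types that occur.

Two proper embeddings $f,f'\colon M\to\R^N$ are \emph{isotopic} if $f'=\Phi\circ f$ for an orientation preserving diffeomorphism $\Phi$ of $\R^N$; every such $\Phi$ is isotopic to the identity. A proper embedding is \emph{ribbon} if it is isotopic to one that misses the origin and on which the distance to the origin is a Morse function without local maxima.

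\begin{theorem}\label{th:intro}
Let $M$ be an open Riemann surface. A proper smooth embedding $M\to\R^4$ is isotopic to a proper harmonic embedding if and only if it is ribbon.
\end{theorem}

Every open surface has ribbon embeddings in $\R^4$, so this contains \cite[Theorem 1.1]{AL}. The closest earlier statement about knot types that we know of is due to Hass \cite{Hass}: a knot in the $3$-sphere is ribbon precisely when it has a representative bounding an embedded minimal disc in the $4$-ball. As in his work, necessity comes from the maximum principle. The difficulty lies in the converse, where the surface is noncompact, may have infinite topology, and carries a prescribed complex structure.

Our proof uses no complex analysis and works in all dimensions. The following is the main result; its critical case is $N=n+2$.

\begin{theorem}\label{th:main}
Let $M$ be an open connected Riemannian manifold of dimension $n\ge2$, let $N\ge n+2$, and let $f\colon M\to\R^N$ be a proper smooth embedding. The following are equivalent.
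\begin{enumerate}[\rm (i)]
\item $f$ is isotopic to a proper harmonic embedding.
\item $f$ is ribbon.
\item $f$ is isotopic to an embedding whose last component is a Morse exhaustion function without local maxima.
\end{enumerate}
\end{theorem}

In particular, {\rm (i)} does not depend on the metric, which need not be complete. The existence problem thus becomes a topological one.

\begin{corollary}\label{co:main}
An open connected Riemannian $n$-manifold $M$, $n\ge 2$, admits a proper harmonic embedding into $\R^{n+2}$ in each of the following cases:
\begin{enumerate}[\rm (a)]
\item $n=2$, with $M$ orientable or not;
\item $n=3$ and $M$ is orientable;
\item $M$ admits an injective immersion into $\R^{n+1}$.
\end{enumerate}
\end{corollary}

In case (b) the dimension $7$ of Greene and Wu drops to $5$. This is optimal, since the punctured real projective $3$-space does not embed in $\R^4$ at all \cite{Epstein}.

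From \cite{AL} we borrow the principle that one coordinate may be left uncontrolled wherever the others already separate points. We apply it with infinitely many directions. The harmonic map will have the form
\[
X=Y+\sum_e h_e\,e,
\]
where the $e$ are constant vectors, the $h_e$ are functions with disjoint supports, and the following conditions hold.
\begin{enumerate}[11]
\item[$\bullet$] $Y$ is a proper embedding isotopic to $f$, with image in a vertical solid cylinder. It is harmonic outside certain sets, called drains, that lead to infinity in $M$.
\item[$\bullet$] The lines with direction $e$ through $Y(\supp h_e)$ do not meet $Y(M)$ again, nor do they meet the lines belonging to other directions. Hence $X$ is isotopic to $Y$, however large the $h_e$ may be.
\item[$\bullet$] The directions allowed in each drain form a basis of $\R^N$. Runge's theorem then provides functions $h_e$ that cancel $\Delta Y$.
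\end{enumerate}
We build $Y$ from harmonic pieces that are thin in $M$ and very tall in $\R^N$. The rest of $M$ is absorbed by the drains one small patch at a time, each patch at its own height.

Theorem \ref{th:main} is deduced in Section \ref{sec:main} from three lemmas, which are proved in Sections \ref{sec:geometry} and \ref{sec:junction}. Corollary \ref{co:main} is proved in Section \ref{sec:cor}.

\begin{remark}
Both alternatives occur already for planes in $\R^4$. The interior of the standard ribbon disc for a knot $k\#(-k)$ gives a ribbon plane whose complement has the group of $k$. So $\mathbb C$ and the unit disc each have infinitely many nonisotopic proper harmonic embeddings into $\R^4$. On the other hand, the group of the exterior of a ribbon surface in a ball is generated by loops in the boundary sphere; see the handle decomposition in \cite[Section 6.2]{GS}. A ribbon plane that is flat outside a compact set therefore has cyclic group. Consequently, the plane obtained from the spun trefoil by sending one of its points to infinity has no harmonic representative, for any metric.
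\end{remark}

\begin{remark}
The implication (i)$\Rightarrow$(ii) also holds for $N=n+1$, but we do not prove the converse for hypersurfaces. Our method needs lines that meet a level set of the height exactly once and transversely, and a closed hypersurface of $\R^n$ has none. Explicit embedded harmonic surfaces in $\R^3$ can be found in \cite{CLW}. Also, unlike \cite[Theorem 1.2]{AL}, Theorem \ref{th:intro} does not provide a holomorphic component or single-valued harmonic conjugates.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\noindent
Manifolds, metrics and maps are smooth. We fix $M$, $n$ and $N$ as in Theorem \ref{th:main}, put $m=N-1\ge n+1$, and write $\R^N=\R^m\times\R$. The last coordinate is the \emph{height}, and $\vt=(0,1)$ is the vertical unit vector. The \emph{horizontal part} of $v\in\R^N$ is denoted by $\bar v\in\R^m$, and the \emph{slope} of $v$ is $|v-\bar v|/|\bar v|$. Let $\B$ be the open unit ball of $\R^m$. A \emph{region} is a compact, possibly disconnected, $n$-dimensional submanifold $K\subset M$ with smooth boundary $\bb K$. We use freely the isotopy extension theorem for compact submanifolds, uniqueness of collars, and elementary Morse theory \cite{Hirsch,Milnor}.

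For a region $K$, let $\Gcal_K\mu$ be the solution of $\Delta u=\mu$ on $K$ with $u=0$ on $\bb K$. By the $W^{2,p}$ estimates and the Sobolev embedding theorem \cite[Chapters 7 and 9]{GT},
\begin{equation}\label{eq:green}
\Gcal_K\colon L^{2n}(K)\to C^1(K)\quad\text{is a compact operator.}
\end{equation}
In particular, a bounded function supported on a set of small volume has a $C^1$-small potential. We also need the Runge theorem of Lax \cite{Lax} and Malgrange \cite{Malgrange}, which applies to smooth metrics by unique continuation; see also \cite{GW}.

\begin{theorem}\label{th:runge}
Let $C\subset M$ be a compact set such that $M\setminus C$ has no relatively compact components, and let $k\ge0$. Every function harmonic near $C$ can be approximated on $C$, with its derivatives up to order $k$, by harmonic functions on $M$.
\end{theorem}

\begin{definition}
Let $Y\colon P\to\R^d$ be an embedding of a manifold. A \emph{marked set} is a pair $(W,E)$, where $W\subset P$ and $E\subset\R^d$ is finite. Two marked sets $(W,E)$ and $(W',E')$ are \emph{compatible} if, for all $e\in E$ and $e'\in E'$, the space $\R e+\R e'$ contains
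\begin{enumerate}[11]
\item[$\bullet$] no secant $Y(x)-Y(x')$ with $x\in W$, $x'\in W'$, $x\ne x'$, and
\item[$\bullet$] no nonzero vector tangent to $Y$ at a point of $W\cap W'$.
\end{enumerate}
A family of marked sets is \emph{clean} if any two members, equal or not, are compatible, and every member is compatible with $(P,\{0\})$.
\end{definition}

Distinct nonzero marking vectors will always have nonparallel horizontal parts, so the spaces $\R e+\R e'$ depend continuously on them. Since limits of directions of shrinking secants are tangent directions, we have the following stability property.
\begin{enumerate}[(S)]
\item[(S)] Compatibility of compact marked sets survives $C^1$-small changes of $Y$, small enlargements of the sets, and small changes of the nonzero marking vectors (equal vectors being kept equal).
\end{enumerate}

A \emph{family of drains} in $M$, or in a region $K$, is a locally finite family of pairwise disjoint closed sets $W$, each marked with a basis $E$ of $\R^N$ whose vectors have slope at most $1$. We write $W^\circ$ for the interior of $W$ relative to $M$ or $K$. A map $Y$ into $\R^N$ is \emph{harmonic modulo the drains} if $Y+\sum_e h_e\,e$ is harmonic for some functions $h_e$ with pairwise disjoint supports, where $e$ runs over all marking vectors and $\supp h_e\subset W^\circ$ for the drain $W$ marked by $e$.

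\begin{lemma}\label{le:shear}
Let $Y\colon M\to\B\times\R$ be an embedding, proper in $\R^N$, that is harmonic modulo a clean family of drains. Then $Y$ is isotopic to a proper harmonic embedding.
\end{lemma}

\begin{proof}
A line of slope at most $1$ through $Y(x)$ meets the ball of radius $R$ about the origin only if the height of $Y(x)$ is at most $2R+1$ in absolute value. Hence the sets $L_e=Y(\supp h_e)+\R e$ are closed and form a locally finite family. By cleanness they are pairwise disjoint. Choose functions $0\le\zeta_e\le1$ on $\R^N$ with disjoint, locally finite supports, such that $\zeta_e=1$ on $L_e$.

The composition of $Y$ with the projection to $\R^N/\R e$ is proper. It is immersive at each point of $\supp h_e$, and no other point has the same image as that point. A partition of unity on $\R^N/\R e$ therefore gives a function $H_e$ on $\R^N$, constant along $e$, with $H_e\circ Y=h_e$. Every nonconstant trajectory of the vector field $\sum_e\zeta_eH_e\,e$ stays on a line on which the field is bounded. So the field is complete, and its time-one map carries $Y$ to $Y+\sum_e h_e\,e$.
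\end{proof}

\begin{lemma}\label{le:drain}
Let $K\Subset K'$ be regions, $K$ possibly empty, such that $M\setminus K'$ has no relatively compact components. Consider a family of drains in $K'$ such that every component of every $W^\circ\setminus K$ meets $\bb K'$. Let $Y\colon K'\to\R^N$ satisfy $\supp\Delta Y\subset\bigcup W^\circ\setminus\bb K'$. Suppose that $Y+\sum_e h_e\,e$ is harmonic on $K$, where the functions $h_e$ on $K$ have pairwise disjoint supports contained in the corresponding sets $W^\circ$.

Then $Y$ can be approximated in $C^1(K')$ by maps $Y'$ that are harmonic modulo the drains, by means of functions extending the $h_e$. Moreover, $Y'=Y$ on $\bb K'$ and $Y'-Y$ is harmonic on $K$.
\end{lemma}

\begin{proof}
Write $\Delta Y=\sum_e\mu_e\,e$, with $\mu_e$ supported in the drain marked by $e$. On $K$ we have $\mu_e=-\Delta h_e$.

Up to a set of small volume, each $W^\circ\setminus K$ is a finite union of disjoint coordinate cubes. Subdivide them finely. In each small cube place $N$ disjoint closed balls, one for each marking vector $e$ of $W$, occupying a fixed fraction of its volume. Let $\nu_e'$ be a sum of standard bumps on the balls of $e$ that has the same integral as $\mu_e$ over every small cube. As the mesh tends to zero, $\nu'_e$ stays bounded and converges weakly to $\mu_e$ on the cubes. By \eqref{eq:green} we may assume that the potential of $\mu_e\mathbf 1_{K'\setminus K}-\nu_e'$ is $C^1$-small.

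Choose finitely many disjoint connected compact sets $P\subset\bb K\cap\bigcup W^\circ$ whose interiors in $\bb K$ cover the sets $\bb K\cap\supp h_e$, each $P$ meeting exactly one of these. Join each ball and each $P$ to $\bb K'$ by an arc that runs in $W^\circ\setminus K$ and misses the other balls and arcs. This can be done one arc at a time. Indeed, removing a ball, or an arc that ends on $\bb K'$, preserves the property that every component meets $\bb K'$. We let the arc from $P$ start along a line of a fixed outer collar of $\bb K$.

Extend $h_e$ smoothly into this collar, with support over the interiors of its sets $P$. Let $\rho$ be a cutoff function equal to $1$ on $K$ and on the collar of width $\kappa/2$, and to $0$ beyond the collar of width $\kappa$. Then $\mu_e+\Delta(\rho h_e)=\nu_e+r_e$, where
\[
\nu_e=\nu_e'+\Delta(\rho h_e)-\rho\Delta h_e,\qquad r_e=\mu_e-\nu_e'+\rho\Delta h_e .
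\]
The function $r_e$ vanishes on $K$, and $\Gcal_{K'}r_e$ is $C^1$-small for small $\kappa$. The function $\nu_e$ is supported in the balls and the sets $P\times[\kappa/2,\kappa]$ that belong to $e$. Let $N_e\subset W^\circ\setminus K$ be a thin relatively open neighborhood of these sets and of the arcs leading from them to $\bb K'$.

Solve $\Delta u_e=\nu_e$ near $K'$. Every component of $N_e$ meets $\bb K'$, so Theorem \ref{th:runge} applies to $K'\setminus N_e$. After subtracting a harmonic function, we may assume that $u_e$ is as small as we wish in $C^2$ on that set. Let $\zeta_e$ be a cutoff function, fixed beforehand, equal to $1$ on $N_e$ and supported in a slightly larger neighborhood disjoint from $K$. Put
\[
h_e'=\rho h_e-\zeta_eu_e,\qquad Y'=Y-\sum_e\big(\Gcal_{K'}r_e+(1-\zeta_e)u_e\big)e+H,
\]
where $H$ is the harmonic map for which $Y'=Y$ on $\bb K'$. All the corrections to $Y$ are $C^1$-small, and they are harmonic on $K$. The $h_e'$ have disjoint supports, and $Y'+\sum_eh_e'\,e$ is harmonic.
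\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

\noindent
We begin with the two easy implications. If $X$ is a proper harmonic embedding, then $|X-y|^2$ is a positive Morse function for almost every $y\in\R^N$. It is strictly subharmonic, so it has no local maxima. This proves (i)$\Rightarrow$(ii).

Next suppose that $|f|$ is a positive Morse function without local maxima. Since $n<m$, we may assume after a rotation that $f(M)$ misses the downward vertical ray. Consider the flow on the unit sphere from the south pole to the north pole. Applying it on each sphere about the origin, for a time that depends smoothly on the radius, we move $f(M)$ into a narrow cone about the upward ray. On this cone, away from the origin, the map $y\mapsto|y|\,y/y_N$ agrees with a ray-preserving diffeomorphism of $\R^N$, and it turns $|f|$ into the height. This proves (ii)$\Rightarrow$(iii).

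It remains to prove (iii)$\Rightarrow$(i). Let $f=(F,\tau)$, where $\tau$ is a Morse exhaustion without local maxima. We may assume that its critical values are distinct. Choose regular values $b_1<b_2<\cdots\to\infty$, with $b_1<\min\tau<b_2$, such that each $C_j=\tau^{-1}([b_j,b_{j+1}])$ contains at most one critical point. If it contains one, we take $b_j$ close to the critical value, as specified in Section \ref{sec:geometry}. Fix a gradient-like vector field $\xi$ for $\tau$, radial in Morse coordinates near the minima. A \emph{trajectory} will mean a trajectory of $\xi$.

A \emph{frame} is a set of $N$ pairwise nonparallel vectors spanning $\R^m$. A \emph{lift} of a frame is a basis of $\R^N$ that projects onto it and has slopes at most $1$. Every frame has lifts arbitrarily close to it. An \emph{anchored link} is an embedding $\lambda\colon\Sigma\to\B$ of a closed $(n-1)$-manifold, together with finitely many points of $\Sigma$, the \emph{anchors}, which are marked with frames and form a clean family. Several anchors may share a frame. For $a\in\Sigma$ and $\nu\in\R^m$ we put
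\[
\Kcal(a,\nu)=d\lambda(T_a\Sigma)+\{\alpha\nu+\beta\vt\colon\alpha\beta\ge0\}\subset\R^N .
\]

The first lemma carries an anchored link past a critical point by a harmonic map.

\begin{lemma}\label{le:trace}
Let $\varphi$ be an orientation preserving diffeomorphism of $\R^m$ such that $\varphi\circ F$, restricted to $\tau^{-1}(b_j)$, is an anchored link. After changing $\xi$ in the interior of $C_j$, there are a region $V\subset C_j$ with boundary $\tau^{-1}(b_j)\cup\Sigma$ and an embedding $(G,s)\colon V\to\B\times[0,1]$ with the following properties.
\begin{enumerate}[\rm (i)]
\item $s^{-1}(0)=\tau^{-1}(b_j)$, $s^{-1}(1)=\Sigma$, and $ds(\xi)>0$ on $\bb V$. Moreover, $G=\varphi\circ F$ on $\tau^{-1}(b_j)$.
\item $\Pi=\overline{C_j\setminus V}$ is a product $\Sigma\times[0,1]$ along trajectories. There is a diffeomorphism $\Theta\colon\R^m\times[b_j,b_{j+1}]\to\R^m\times[0,1]$, given by $\varphi$ on the bottom face, with $\Theta\circ f=(G,s)\circ\kappa$. Here $\kappa\colon C_j\to V$ is a diffeomorphism that slides points along trajectories and is the identity outside a small neighborhood of $\Pi$.
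\item If $C_j$ contains a minimum of $\tau$, then one component $Q$ of $V$ is a ball about it; otherwise put $Q=\varnothing$. The map $G$ is harmonic on $V$, and $s$ is harmonic on $V\setminus Q$. Moreover, $G|_Q$ is an embedding whose image misses $G(V\setminus Q)$.
\item The trajectories from the anchors reach $\Sigma$. These arcs, marked with the frames of the anchors as horizontal vectors, form a clean family for $(G,s)$. The lines of $\R^m$ through their $G$-images, in the directions of their frames, miss $G(Q)$.
\item If $Q\ne\varnothing$, there are a point $a\in\bb Q$, a frame with a distinguished lift $\hat E$, and a vector $w\in\R^m$ not parallel to any vector of the frame, such that
\[
(\R e+\R e')\cap\Kcal\big(a,dG(\xi_a)\big)=\{0\}\quad\text{for all } e\in\hat E,\ e'\in\hat E\cup\{w\}.
\]
The lines through $G(a)$ in the directions of this frame meet $G(V)$ only at $G(a)$, are not tangent to $G(Q)$, and miss the lines in {\rm (iv)}.
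\item The endpoints of the arcs in {\rm (iv)}, together with $a$ if $Q\ne\varnothing$, make $G|_\Sigma$ an anchored link.
\end{enumerate}
These properties persist if $s|_Q$ is replaced by any other function satisfying {\rm (i)}.
\end{lemma}

We say that the anchor $a$ in (v) is \emph{born} in $V$. The second lemma covers a link by patches. It adds new anchors, through which the patches will be drained.

\begin{lemma}\label{le:plan}
Let $\lambda\colon\Sigma\to\B$ be an anchored link with set of anchors $A$. For $l=1,\dots,r$ there are an open set $O_l\subset\Sigma$, a new frame $E_l$, and a finite set $A_l\subset O_l$ meeting every component of $O_l$, such that:
\begin{enumerate}[\rm (a)]
\item $O_1\cup\dots\cup O_r=\Sigma\setminus A$.
\item $(\overline O_l,E_l)$ is compatible with itself, with $(\Sigma,\{0\})$, and with every anchor in $A$.
\item If $k<l$, then $A_k\cap O_l=\varnothing$ and $(A_k,E_k)$ is compatible with $(O_l,E_l)$.
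\end{enumerate}
Given one anchor $a\in A$ and a nonempty open subset of $\R^m$, we can also arrange that $E_l$ lies in this subset whenever $a\in\overline O_l$.
\end{lemma}

By (b) and (c), adding the points of each $A_l$, marked with $E_l$, gives again an anchored link.

Starting from the empty link $\tau^{-1}(b_1)$, we apply the two lemmas alternately. At stage $j$, Lemma \ref{le:trace} gives $V_j$, $\Sigma_j$, $\Pi_j$, $Q_j$, $(G_j,s_j)$, $\Theta_j$, and the anchored link $\lambda_j=G_j|_{\Sigma_j}$, whose anchors we call \emph{old}. Lemma \ref{le:plan} then adds the \emph{new} anchors. If an anchor is born in $V_j$, we use the last assertion of Lemma \ref{le:plan} with a neighborhood of $w$ so small that the displayed condition in (v) holds for all $e'$ in it. The trajectories in $\Pi_j$ transport all anchors to $\tau^{-1}(b_{j+1})$, and the top face of $\Theta_j$ provides the next $\varphi$.

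The regions $K_j=\{\tau\le b_j\}\cup V_j$ exhaust $M$, and $\bb K_j=\Sigma_j$. Since $\tau$ has no local maxima, $M\setminus K_j$ has no relatively compact components. For large numbers $\Lambda_j$, put $T_0=0$, $T_j=\Lambda_1+\dots+\Lambda_j$, and
\[
Z_j=(G_j,\,T_{j-1}+\Lambda_js_j)\colon V_j\to\B\times[T_{j-1},T_j].
\]
The \emph{cables} in $V_j$ will be thin closed tubes of trajectories about the arcs in Lemma \ref{le:trace}(iv) and, if $Q_j\ne\varnothing$, a small closed half-ball in $Q_j$ at the anchor born there.

Fix a convex $C^1$-open neighborhood $\Ucal_j$ of $\lambda_j$ consisting of embeddings into $\B$. Let $R_j=\Pi_j\cup\{\Lambda_{j+1}s_{j+1}\le1\}$; for large $\Lambda_{j+1}$ this is a product along trajectories. A map $R_j\to\R^N$ is \emph{of product type} if its height increases from $T_j$ to $T_j+1$ with positive derivative along every trajectory, and its horizontal part on every level set, identified with $\Sigma_j$ along trajectories, belongs to $\Ucal_j$. Such a map is an embedding. Two such maps that agree near $\bb R_j$ are joined by an isotopy fixed near $\bb R_j$. To see this, interpolate linearly both the positions of the level sets and the horizontal parts.

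An embedding $Y\colon K_j\to\B\times\R$, together with a clean family of drains in $K_j$, is \emph{admissible} if the following hold, for a number $\eta_j>0$ to be chosen.
\begin{enumerate}[({A}1)]
\item There is one drain for each frame of an old anchor of $\Sigma_j$. It is marked with a lift of that frame, namely the distinguished lift if there is one. In $V_j^+=\{s_j\ge1/2\}$ it coincides with the union of the cables of that frame.
\item $Y=Z_j$ on $\Sigma_j$, and $\|Y-Z_j\|_{C^1(V_j^+)}<\eta_j$. The height of $Y$ is less than $T_j-\Lambda_j/3$ on $K_j\setminus V_j^+$.
\item $Y$ is harmonic modulo the drains.
\end{enumerate}

The next lemma is the core of the proof.

\begin{lemma}\label{le:main}
The cables, the functions $s_j|_{Q_j}$, and the numbers $\Lambda_j\ge10$ and $\eta_j$ can be chosen so that there is an admissible embedding of $K_1$ isotopic to $Z_1$ and arbitrarily $C^1$-close to it, and so that the following holds for all $j$.

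For every admissible $Y\colon K_j\to\R^N$ there is an admissible $Y'\colon K_{j+1}\to\R^N$ whose drains contain those of $Y$, with the same marks, and whose functions $h_e$ extend those of $Y$. It has the form $Y'=Y^\sharp+g$, where:
\begin{enumerate}[\rm (i)]
\item $Y^\sharp$ equals $Y$ on $K_j$, equals $Z_{j+1}$ near the closure of $V_{j+1}\setminus R_j$, and is of product type on $R_j$. Near $\Sigma_j$ it agrees with any prescribed smooth extension of $Y$.
\item $g$ is harmonic on $K_j$. It is as small as desired in $C^0(K_{j+1})$ and in $C^1(K_j\cup V_{j+1}^+)$, and $Y^\sharp+\vartheta g$ is an embedding for every $\vartheta\in[0,1]$.
\end{enumerate}
\end{lemma}

Assuming these lemmas, we finish the proof. After rescaling heights, the maps $\Theta_j$ agree on their common faces and carry $f(M)$ onto $\bigcup_jZ_j(V_j)$. Round the corners of this union just above the heights $T_j$, and slide the parametrization along trajectories in disjoint neighborhoods of the $R_j$. This gives an embedding $Z$ of $M$, isotopic to $f$, that is of product type on each $R_j$ and agrees with the maps $Z_j$ elsewhere.

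Lemma \ref{le:main} produces a sequence of admissible embeddings $Y_j$ of $K_j$. We extend them inductively to $M$, so that $Y_j$ is of product type on $R_j$ and equals $Z$ beyond a compact part of $K_j\cup\mathring R_j$. To do so, continue $Y^\sharp$ by $Z$ and cut off the perturbation $g$ in $R_{j+1}$. The first map $Y_1$ is extended in the same way and is isotopic to $Z$.

By isotopy extension, $Y_{j+1}=\Psi_j'\circ\Psi_j\circ Y_j$ for two compactly supported diffeomorphisms of $\R^N$. The first, $\Psi_j$, carries $Y_j$ to $Y^\sharp$ and is supported between the heights $T_j$ and $T_j+1$. The second realizes the isotopy $Y^\sharp+\vartheta g$ and moves points by less than $2^{-j}$. Since $g$ is small and harmonic on $K_j$, we may also take $\Psi'_j$ as $C^j$-close to the identity as we wish below the height $T_j-1$.

Choose the perturbations to decrease fast enough. On any bounded set, only finitely many $\Psi_j$ then affect the successive compositions of these diffeomorphisms or their inverses, and the compositions converge to a diffeomorphism of $\R^N$. Hence $Y=\lim Y_j$ is a proper embedding isotopic to $f$, and we may assume that its image lies in $\B\times\R$.

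The increasing unions of the drains form a family of drains in $M$. By (S), rapid convergence ensures that it is clean for $Y$ on every $K_j$, and therefore on $M$. The functions $h_e$ are defined on all of $M$, and $Y+\sum_eh_e\,e$ is a locally uniform limit of harmonic maps. Lemma \ref{le:shear} now gives (i). This proves Theorem \ref{th:main}, and with it Theorem \ref{th:intro}, subject to the three lemmas.

\section{Proofs of Lemmas \ref{le:trace} and \ref{le:plan}}\label{sec:geometry}

\noindent
Whenever a frame is chosen generically, we require in particular that its vectors not be parallel to those of any earlier frame.

\begin{proof}[Proof of Lemma \ref{le:trace}]
Let $q$ be the critical point in $C_j$, let $c=\tau(q)$, and write $b=b_j$. If there is no critical point, the same proof applies with $c=b$ and with the sets $O$ and $D$ below empty.

We first specify $b$. The map $F$ is injective on $\tau^{-1}(c)$, immersive at $q$, and immersive along the level sets of $\tau$ elsewhere. As $b$ and $b'>c$ approach $c$, two points of $C=\tau^{-1}([b,b'])$ with the same image under $F$ become arbitrarily close. We can therefore find a neighborhood $O$ of $q$ and a constant $k$ such that, for $b$ and $b'$ close to $c$, the descending disc $D$ of $q$ in $C$ lies in $O$ and the following holds.
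\begin{enumerate}[(*)]
\item[($*$)] There are finitely many flow boxes in $C\setminus O$, each the product of a convex ball and $[b,b']$ in coordinates $(p,\tau)$, with this property for every map $G$ that is $C^1$-close to $F$. Two distinct points of $C$ with the same image under $G$ lie in a common box and satisfy $|p-p'|\le k|\tau-\tau'|$. Likewise, a nonzero vector in $\ker dG$ is based in a box and satisfies $|dp|\le k|d\tau|$.
\end{enumerate}
This choice depends only on $f$, and ($*$) is unaffected by composing $F$ with a diffeomorphism of $\R^m$. From now on we write $F$ for $\varphi\circ F$, and put $S=\tau^{-1}(b)$.

Since $q$ is not a maximum, $\dim D\le n-1$. A small change of $\xi$ in $O$ therefore moves the sphere $\bb D\subset S$ off the anchors. By ($*$), $F$ is injective on $S\cup D$. Composing $F$ with an isotopy of $\R^m$ that fixes $F(S)$ pointwise, we first push $F(D)$ into $\B$. Then, as $\dim D+1<m$, we push it off the finitely many lines through the anchors in the directions of their frames.

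If $q$ is a minimum, split $dF(T_qM)=H\oplus\R\nu$ according to a Morse coordinate hyperplane and its axis. Take $w\notin dF(T_qM)$, and consider the vectors $e_i=w+c_i(\vt-\nu)$, where $c_1,\dots,c_N$ are distinct small positive numbers. Any two of $w,e_1,\dots,e_N$ span the plane $\R w+\R(\vt-\nu)$, which meets $H+\{\alpha\nu+\beta\vt\colon\alpha\beta\ge0\}$ only at $0$. Any two of the $\bar e_i$ span $\R w+\R\nu$, which meets $H$ only at $0$. These conditions are open. A generic small perturbation turns the $e_i$ into a lift $\hat E$ of a frame whose lines through $F(q)$ miss $F(S)$ and the lines of the anchors.

Now we make the map harmonic. Let $0\le\zeta\le1$ equal $1$ near $S\cup D$ and have support of small volume, and set $G=F-\Gcal_{C_j}(\zeta\Delta F)$. This map is harmonic near $S\cup D$, equals $F$ on $S$, and is $C^1$-close to $F$ by \eqref{eq:green}.

On the components of $C_j$ that meet $S$, let $s_0$ be harmonic with boundary values $0$ on $S$ and $1$ on $\tau^{-1}(b_{j+1})$. By Hopf's lemma, $\{s_0\le\epsilon\}$ is a thin collar of $S$ for small $\epsilon$, and its level sets are $C^1$-close to $S$. Let $V$ be the union of this collar and a much thinner neighborhood of $D$, with upper boundary $\Sigma$ transverse to $\xi$, as in the usual handle attachment. If $q$ is a minimum, that neighborhood is a small round ball $Q$, and we let $a\in\bb Q$ be its point in the direction of $\nu$.

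On $V\setminus Q$ let $s$ be harmonic with boundary values $0$ on $S$ and $1$ on $\Sigma$. On $Q$ take any function as in (i). Then (i) and (iii) hold. On the collar, $s-s_0/\epsilon$ is harmonic, is bounded by $1$, and has zero boundary values except near $D\cap\{s_0=\epsilon\}$. This set has measure zero in the boundary of the collar. So, as the handle shrinks, $s\to s_0/\epsilon$ smoothly on the collar away from $D$. We may thus assume that
\begin{equation}\label{eq:steep}
k\,|\partial_ps|<\partial_\tau s\quad\text{in the flow boxes,}
\end{equation}
and that the level sets of $s$ near the anchors are $C^1$-close to $S$.

Properties (iv)--(vi) now follow from the choices above if $G$ is close to $F$ and $V$ is thin. For instance, a line as in (iv) can meet $G(V)$ only near its anchor. There it meets the image of the relevant level set only once, and not tangentially, by (S).

Conditions ($*$) and \eqref{eq:steep} imply that $(G,s)$ is an embedding. Indeed, in a box the top of $V$ is a graph of slope less than $1/k$. So the segment between two points with the same $G$-image stays in $V$, and $s$ is strictly monotone along it. The same inequality shows that $ds\ne0$ on $\ker dG\setminus\{0\}$.

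This argument applies to any region and function satisfying \eqref{eq:steep}, and to any map on the segment from $F$ to $G$. We use it to prove (ii). First shrink $C_j$ to $C$ through sublevel sets. Then lower the top of $C$ to $\Sigma$ along trajectories, linearly in $\tau$. On the intermediate regions use height functions that satisfy (i) and are affine in $\tau$ along the trajectories in the boxes; they satisfy \eqref{eq:steep}. Finally, interpolate linearly to $(G,s)$. Together with the isotopy of $\R^m$ used earlier, this joins $(\varphi\times\mathrm{id})\circ f$, with its height normalized, to $(G,s)\circ\kappa$. The embeddings along the way map into $\R^m\times[0,1]$, are transverse to the faces, and are fixed on $S$. Isotopy extension gives $\Theta$.

The last assertion of the lemma follows by linear interpolation, since $G$ alone embeds $Q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:plan}]
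Let $p\in\Sigma$. For almost every frame $E$, the marked point $(\{p\},E)$ is compatible with $(\Sigma,\{0\})$, with itself, and with all the anchors. Indeed, the secant directions from $\lambda(p)$ form a null set, and a generic $2$-plane meets $d\lambda(T_p\Sigma)$ trivially because $(n-1)+2\le m$. For a vector $e'$ in the frame of an anchor $a$, it suffices that the vectors of $E$ avoid a proper subspace of $\R^m$. This subspace is $\R e'+\R(\lambda(p)-\lambda(a))$ if $p\ne a$, and $\R e'+d\lambda(T_a\Sigma)$ if $p=a$.

By (S) and compactness, $\Sigma$ is covered by open balls $B_1,\dots,B_{r'}$ with frames $E_l$ satisfying (b), and (b) persists under small changes of the frames. For the last assertion, choose the frame at $p=a$ in the given open set, and choose the balls about other points so that their closures miss $a$.

We define $O_l$ and $A_l$ in increasing order of $l$. Let $a\in A_k$ with $k<l$, and let $e'\in E_k$. The map
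\[
\Sigma\setminus\{a\}\to\mathbb P(\R^m/\R e'),\qquad p\mapsto[\lambda(p)-\lambda(a)],
\]
is well defined, and its target has dimension $m-2\ge n-1$. By Sard's theorem, the preimage of $[e]$ is discrete for almost every $e\in\R^m$. It does not accumulate at $a$ unless $e\in\R e'+d\lambda(T_a\Sigma)$. So, after a small perturbation of $E_l$, all these preimages with $e\in E_l$ are finite.

Let $O_l$ be $B_l$ with these preimages, the set $A$, and the sets $A_k$ with $k<l$ removed. It has finitely many components, and we let $A_l$ contain one point of each. Then (c) holds.

Only finitely many points of $\Sigma\setminus A$ remain uncovered, and none of them is an anchor. Give them generic frames one after another, as in the first paragraph, so that together with all the anchors they form a clean family. Append to the list small disjoint balls about these points, each with its center as the set $A_l$. Conditions (b) and (c) hold by (S).
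\end{proof}

\section{Proof of Lemma \ref{le:main}}\label{sec:junction}

\noindent
The proof has six steps. The first two fix the data for all $j$, independently of $Y$. In the next two we join $Y$ to $Z_{j+1}$ across $\Pi_j$ by a map that is harmonic outside the drains. We then check cleanness and apply Lemma \ref{le:drain}. We write $\Sigma$, $\lambda$, $T$, $Q$, $G$ for $\Sigma_j$, $\lambda_j$, $T_j$, $Q_j$, $G_j$. The symbols $O_l$, $E_l$, $A_l$ refer to Lemma \ref{le:plan} for $\lambda_j$.

\subsubsection*{Step 1: The patches and the cables}
For an old anchor $a$, put $\nu_a=dG(\xi_a)$ if $a$ is born in $V_j$, and $\nu_a=0$ otherwise. Raise the vectors of the frame of $a$ to vectors of slope at most $1$. This may be done arbitrarily if $\nu_a=0$; otherwise we use the distinguished lift. Consider the spaces $\R e+\R e'$, where $e$ is one of the raised vectors, and $e'$ is a raised vector, or $0$, or a vector of some $E_l$ with $a\in\overline O_l$.

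These spaces meet $\Kcal(a,\nu_a)$ only at $0$. For $\nu_a=0$ this follows from compatibility by taking horizontal parts, and otherwise it follows from Lemma \ref{le:trace}(v). They form a compact family, so they all miss a symmetric open cone $\Kcal_a\supset\Kcal(a,\nu_a)\setminus\{0\}$. We shall use the following observation.
\begin{enumerate}[(C)]
\item[(C)] Consider a map into $\R^N$ defined on the product of a convex coordinate ball about $a$ and an interval. Suppose that its derivative in the first factor is close to $d\lambda_a$. Suppose also that its derivative in the second factor is nonzero and makes a small angle with the convex cone generated by $\nu_a$ and $\vt$. Then all its secants and nonzero tangent vectors lie in $\Kcal_a$.
\end{enumerate}
To see this, integrate along one factor and then along the other. The closeness required depends only on $d\lambda_a$, $\nu_a$ and $\Kcal_a$.

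Choose disjoint coordinate balls $\Omega_a\subset\Sigma$ about the old anchors, with $\Omega_a\cap\overline O_l=\varnothing$ unless $a\in\overline O_l$. If $\nu_a\ne0$, let $\Omega_a^Q$ be a short collar of $\Omega_a$ in $Q$ along trajectories; otherwise put $\Omega_a^Q=\varnothing$. Take these sets so small that $d\lambda$ on $\Omega_a$, and $dG$ on $\Omega_a^Q$, vary by much less than (C) allows.

Let $U_0\Subset\bigcup_a\Omega_a$ be a union of small balls about the old anchors. By (S), if these balls are small enough there is $\delta>0$ such that
\begin{equation}\label{eq:delta}
\operatorname{dist}\big(\lambda(p)-y,\ \R e+\R e'\big)>\delta
\end{equation}
whenever $p\in\overline U_0\cap\Omega_a$, the vector $e$ is in the frame of $a$, and one of the following holds:
\begin{enumerate}[11]
\item[$\bullet$] $y\in\lambda(\Sigma\setminus\Omega_a)\cup G(Q\setminus\Omega_a^Q)$ and $e'=0$;
\item[$\bullet$] $y\in\lambda(\overline O_l\setminus\Omega_a)$ and $e'\in E_l$;
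\item[$\bullet$] $y\in\lambda(\overline U_0\cap\Omega_{a'})$ and $e'$ is in the frame of $a'$, for an old anchor $a'\ne a$.
\end{enumerate}

Next choose smoothly bounded open sets $U_l\Subset O_l$, $l=1,\dots,r$, such that $A_l\subset U_l$, every component of $U_l$ meets $A_l$, and $U_0,\dots,U_r$ cover $\Sigma$. Write $A_0$ for the set of old anchors.

Having done this for all $j$, we choose the cables. Those in $V_{j+1}\setminus Q_{j+1}$ start from disjoint closed balls $B_a\subset U_l$ about the anchors $a\in A_l$, $0\le l\le r$. By (S) we can take all cables so thin that the following hold.
\begin{enumerate}[11]
\item[$\bullet$] The marked balls $B_a$ form a clean family for $\lambda$. If $a\in A_k$ and $k<l$, then $B_a$ is disjoint from, and compatible with, $(\overline U_l,E_l)$.
\item[$\bullet$] The cleanness and the disjointness of lines in Lemma \ref{le:trace}(iv),(v) hold for the cables in place of the arcs and the point $a$.
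\item[$\bullet$] The cables in $V_j$ meet $\Sigma$ inside $U_0$.
\item[$\bullet$] The half-ball in $Q$ lies in $\Omega_a^Q$, and its $G$-image has diameter much less than $\delta$. Marked with $\hat E$, it is clean for the horizontal embedding $(G,T)$ of $Q$.
\end{enumerate}
The last condition can be met because $dG(T_aQ)\subset\Kcal(a,\nu_a)$.

\subsubsection*{Step 2: The constants}
Only finitely many frames occur up to and including $V_{j+1}$, and their vectors are pairwise nonparallel. Hence there is a constant $D_j$ with the following property, however these vectors are raised with slopes at most $1$.
\begin{equation}\label{eq:range}
\begin{gathered}
\text{If two points of $\B\times\R$ differ by an element of some $\R e+\R e'$,}\\
\text{then their heights differ by at most $D_j$.}
\end{gathered}
\end{equation}

Choose the numbers $\Lambda_j$ so large that, for every $j$, the following three conditions hold.
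\begin{enumerate}[11]
\item[$\bullet$] $\Lambda_j,\Lambda_{j+1}\ge10(D_j+3)$.
\item[$\bullet$] The cables in $V_j\setminus Q_j$ are clean for $Z_j$, however their frames are raised with slopes at most $1$. This is possible by (S), because dividing heights by $\Lambda_j$ makes all slopes at most $1/\Lambda_j$.
\item[$\bullet$] Consider the parts of $V_j\setminus Q_j$ and $V_{j+1}\setminus Q_{j+1}$ with height $T+u$, $|u|\le D_j+3$, in coordinates $(p,u)$, where $p\in\Sigma$ is constant along trajectories. There $Z_j$ and $Z_{j+1}$ are $C^1$-close to $(\lambda(p),T+u)$.
\end{enumerate}
Here, and in the rest of this step, the closeness required is determined by $\Ucal_j$ and the data of Step 1.

If $Q\ne\varnothing$, let $\psi=\Gcal_Q\mu$, where $\mu\ge0$ is a nonzero bump supported in the interior of the half-ball, away from $\bb Q$. Then $\psi<0$ inside $Q$, and $d\psi(\xi)>0$ on $\bb Q$. Put $s_j=1+\epsilon\psi$ on $Q$, with $\epsilon>0$ so small that $Z_j|_Q$ is $C^1$-close to $(G,T)$. Now all the cables in $V_j$ are clean for $Z_j$, and $Z_j$ is harmonic outside the half-ball.

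Finally, choose $\eta_j$ so small that a map $Y$ satisfying (A2) obeys the same closeness conditions as $Z_j$, has height less than $T$ off $\Sigma$, and has height with positive $\xi$-derivative on $\Sigma$.

Since $K_1=Q_1$, Lemma \ref{le:drain} applied to $Z_1$ with $K=\varnothing$ gives the first admissible embedding.

\subsubsection*{Step 3: Crossing $\Pi_j$}
Let $Y$ be admissible on $K_j$, extended smoothly across $\Sigma$. Near $\Pi_j$ use coordinates $(p,\sigma)$ in which $\Pi_j=\Sigma\times[0,1]$ and $p$ is constant along trajectories.

Let $\Gamma(p,u)=(\sigma(p,u),H(p,u))\in\R\times\R^m$ be defined for small $|u|$, with $\partial_u\sigma>0$. It determines a map from a part of $M$ into $\R^N$ by
\begin{equation}\label{eq:germ}
(p,\sigma(p,u))\longmapsto(H(p,u),T+u).
\end{equation}
The map $Y$ near $\sigma=0$, and a smooth extension of $Z_{j+1}$ near $\sigma=1$, arise in this way from pairs $\Gamma^-$ and $\Gamma^+$ with
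\begin{equation}\label{eq:ends}
\Gamma^-(p,0)=(0,\lambda(p)),\qquad\Gamma^+(p,0)=(1,\lambda(p)).
\end{equation}

The terms of the Laplacian of \eqref{eq:germ} that involve $\partial_u^2\Gamma$ are
\[
|\nabla u|^2\Big(\partial_u^2H-\frac{\partial_u^2\sigma}{\partial_u\sigma}\,\partial_uH,\ -\frac{\partial_u^2\sigma}{\partial_u\sigma}\Big).
\]
So, given $\Gamma$ and $\partial_u\Gamma$ along $u=0$, there is exactly one value of $\partial_u^2\Gamma$ there for which the Laplacian vanishes along $u=0$. It depends smoothly and locally on the given data.

Let $\chi_0,\dots,\chi_r$ be a partition of unity subordinate to $U_0,\dots,U_r$, and put $\theta_l=\chi_0+\dots+\chi_l$. Define $\Gamma_{-1}=\Gamma^-$ and
\[
\Gamma_l=(1-\theta_l)\Gamma^-+\theta_l\Gamma^++u^2w_l(p),\qquad l=0,\dots,r,
\]
where $w_l$ makes the Laplacian of the associated map vanish along $u=0$. Then $\Gamma_r=\Gamma^+$. By locality, $\Gamma_l=\Gamma_{l-1}$ for $p$ outside a compact set $S_l\subset U_l$. For $l=0$ this uses that $\Sigma\cap\supp\Delta (Y|_{K_j})$ lies in the cables; we take $S_0$ to contain a neighborhood of this set.

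Choose disjoint closed intervals $J_0<J_1<\dots<J_r$ in $[0,1)$, with $0\in J_0$. Choose nondecreasing functions $\beta_l$ that pass from $0$ to $1$ on a compact interval $I_l$ in the interior of $J_l$. By making these intervals long on a logarithmic scale, we can arrange that $x\beta_l'(x)\le c$ for a prescribed $c>0$. For small $\gamma>0$, set
\[
\Gamma=(\sigma,H)=\Gamma_{-1}+\sum_{l=0}^r\beta_l(u/\gamma)\,(\Gamma_l-\Gamma_{l-1}),\qquad0\le u\le\gamma .
\]
By \eqref{eq:ends}, there is a function $\theta(p,u)\in[0,1]$ such that
\begin{equation}\label{eq:du}
\begin{split}
\partial_u\Gamma={}&(1-\theta)\,\partial_u\Gamma^-(p,0)+\theta\,\partial_u\Gamma^+(p,0)\\
&+\Big(\frac1\gamma\sum_l\beta_l'(u/\gamma)\chi_l,\ 0\Big)+O(c)+O(\gamma),
\end{split}
\end{equation}
where the constant in $O(c)$ depends only on $\Gamma^\pm$. We fix $c$ small and then let $\gamma\to0$. It follows that
\begin{equation}\label{eq:bounds}
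0<\partial_u\sigma=O(1/\gamma),\quad\partial_p\sigma=O(1),\quad\partial_uH=O(1),\quad\|H(\cdot,u)-\lambda\|_{C^1}=O(\gamma).
\end{equation}

Hence \eqref{eq:germ} defines a map on the part of $M$ between $\Sigma$ and the level $T+\gamma$ of $Z_{j+1}$. We identify this part with $\Sigma\times[0,\gamma]$. Continuing the map by $Y$ below and by $Z_{j+1}$ above, we obtain a smooth embedding $Y^\sharp$ of $K_{j+1}$ that satisfies (i).

\subsubsection*{Step 4: The drains and the first correction}
We add the following sets to the drains of $Y$:
\begin{enumerate}[11]
\item[$\bullet$] the boxes $\overline U_l\times\gamma J_l$, for $0\le l\le r$;
\item[$\bullet$] for each $a\in A_l$, the tube over $B_a$ from the top of the $l$-th box onward, continued by its cable up to $\Sigma_{j+1}$;
\item[$\bullet$] the half-ball in $Q_{j+1}$, if there is one.
\end{enumerate}
Each piece is assigned to its frame; a component of the box with $l=0$ goes with the frame of its anchor. Sets belonging to different frames are disjoint, by Step 1. Every component of the interior of a drain outside $K_j$ reaches $\Sigma_{j+1}$. For the moment, the frames $E_1,\dots,E_r$ are left horizontal.

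On $\Sigma\times[0,\gamma]$, outside the sets $S_l\times\gamma I_l$, the map $Y^\sharp$ agrees locally with the map associated with one of the fixed pairs $\Gamma_l$. Remove also $S_0\times\gamma[0,\max I_0]$. What is left has volume $O(\gamma)$ in $M$, and $|\Delta Y^\sharp|=O(\gamma)$ on it.

Let $0\le\zeta\le1$ be supported in the interiors of the drains, away from $\Sigma_{j+1}$. We require $\zeta=1$ on the sets just removed, on $\supp\Delta (Y|_{K_j})$, and on $\supp\Delta Z_{j+1}$. Put
\[
g_0=-\Gcal_{K_{j+1}}\big((1-\zeta)\Delta Y^\sharp\big),\qquad\hat Y=Y^\sharp+g_0 .
\]
Then $\Delta\hat Y=\zeta\Delta Y^\sharp$, the map $g_0$ is harmonic on $K_j$, and \eqref{eq:green} gives
\begin{equation}\label{eq:small}
\|g_0\|_{C^1(K_{j+1})}=O\big(\gamma^{1+1/(2n)}\big)=o(\gamma).
\end{equation}

By \eqref{eq:bounds}, $g_0$ tends to zero in $C^1$ also in the coordinates $(p,u)$. So near the height $T$, the level sets of the height of $Y^\sharp+\vartheta g_0$, $0\le\vartheta\le1$, are graphs over $\Sigma$ on which the horizontal part is $C^1$-close to $\lambda$. At other heights these maps are $C^1$-small perturbations of fixed embeddings. Hence they are embeddings for small $\gamma$.

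\subsubsection*{Step 5: Cleanness}
We show that the marked sets of Step 4 form a clean family for $\hat Y$ when $\gamma$ is small. A failure involves two points $x,x'$ and two vectors $e,e'$, where $e'$ may be $0$, and where $x=x'$ in the tangential case.

If both heights are at most $T-1$, failure is excluded by (S) and the cleanness for $Y$. If both are at least $T+1$, it is excluded by (S) and Step 2. In the remaining case, \eqref{eq:range} shows that both heights are within $D_j+1$ of $T$. In this zone the horizontal part of $\hat Y$ is uniformly close to $\lambda(p)$ outside $Q$, and to $G$ on $Q$. We distinguish two cases.

\emph{One of the vectors, say $e$, belongs to an old frame.} Then $x$ lies over $\overline U_0\cap\Omega_a$ for an old anchor $a$, or in the half-ball at $a$. Taking horizontal parts, \eqref{eq:delta} forces $x'$ to lie over $\Omega_a$ or in $\Omega_a^Q$. In particular, $\R e+\R e'$ is one of the spaces that miss $\Kcal_a$.

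On this part of the zone, $\hat Y$ satisfies the hypotheses of (C). Outside $\Sigma\times[0,\gamma]$ this follows from Steps 1 and 2. On $\Omega_a\times[0,\gamma]$, the derivative in $p$ is controlled by \eqref{eq:bounds}. By \eqref{eq:du}, the derivative in $u$ is, up to an arbitrarily small error, a convex combination of the derivatives of $Y$ and $Z_{j+1}$ along the trajectory, both normalized to have height $1$. Each of these two makes a small angle with the convex cone in (C). So the secant or tangent vector in question lies in $\Kcal_a$, a contradiction.

\emph{Both vectors belong to $E_1\cup\dots\cup E_r\cup\{0\}$.} They are horizontal, so $x$ and $x'$ lie on the same level set of the height of $\hat Y$. The gaps between the intervals $\gamma J_l$ are fixed multiples of $\gamma$, whereas $g_0=o(\gamma)$ by \eqref{eq:small}. Hence this level set misses $K_j$ and meets at most one box. If it meets the $l$-th box, then it meets only tubes that come from $A_k$ with $k\le l$.

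Projected to $\Sigma$, the marked sets present on this level are therefore pairwise compatible for $\lambda$, and compatible with $(\Sigma,\{0\})$, by Step 1 and Lemma \ref{le:plan}(b). The horizontal part of $\hat Y$ on the level set is $C^1$-close to $\lambda$, so (S) excludes a failure.

\subsubsection*{Step 6: The map $Y'$}
Fix $\gamma$. By (S), we may replace $E_1,\dots,E_r$ by lifts so close to them that the family stays clean. It is now a family of drains.

Lemma \ref{le:drain} applies to $\hat Y$ with $K=K_j$ and $K'=K_{j+1}$, where $h_e=0$ on $K_j$ for the new vectors. It gives a map $Y'$ that is harmonic modulo the drains, equals $Z_{j+1}$ on $\Sigma_{j+1}$, and is as $C^1$-close to $\hat Y$ as we wish. If $\gamma$ is small and the approximation is close enough, then $Y'$ is admissible and $g=Y'-Y^\sharp$ satisfies (ii). This proves Lemma \ref{le:main} and completes the proof of Theorem \ref{th:main}.

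\section{Proof of Corollary \ref{co:main}}\label{sec:cor}

\noindent
In each case we construct an embedding into $\R^{n+2}$ whose height is a Morse exhaustion without local maxima, and we apply Theorem \ref{th:main}. Such a function $\tau$ exists on every open connected manifold, for instance by \cite{GW} and the first paragraph of Section \ref{sec:main}.

In case (c) take $(\iota,\tau)$, where $\iota$ is the given injective immersion. In case (a) embed the level sets of $\tau$ as links in $\R^3$, one critical level at a time. At a minimum add a small circle. At a saddle attach an embedded band, with a half twist if the surface requires it.

For case (b), exhaust $M$ by connected regions $N_1\Subset N_2\Subset\cdots$ such that every component of $M\setminus\mathring N_j$ is noncompact and has connected boundary. Choose $\tau$ so that each $\bb N_j$ is a regular level, with a single minimum and no local maxima. On $N_1$, and on each component of $N_{j+1}\setminus\mathring N_j$, let the critical points of index $1$ precede those of index $2$. Then every $1$-handle is attached to a single component of a level set. Moreover, every component of a regular level set cobounds a compact submanifold with some components of some $\bb N_j$.

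A spin structure on $M$ induces a quadratic form $q$ on $H_1(\Sigma;\mathbb Z_2)$ for every closed orientable surface $\Sigma\subset M$ \cite{Johnson,KT}. On the boundary of a compact spin $3$-manifold, this form vanishes on the Lagrangian subspace of classes that are null-homologous in the $3$-manifold. In particular, the Arf invariants of the boundary components add up to zero.

We claim that some spin structure on $M$ has Arf invariant zero on every component of every $\bb N_j$, and hence on every component of every regular level set. Such a structure on $N_{j+1}$ restricts to one on $N_j$. An inverse limit of nonempty finite sets is nonempty, so it suffices to treat a single $N_j$.

Fix any spin structure on $N_j$. Let $(H_i,q_i)$, $i=1,\dots,k$, be the quadratic spaces of its boundary components, and let $L\subset\bigoplus_iH_i$ be the Lagrangian just mentioned. By Poincar\'e duality, changes of spin structure add to $q$ the intersection product with an arbitrary $a\in L$. This changes $\Arf q_i$ by $q_i(a_i)$. The number of $a\in L$ that make all the Arf invariants vanish is therefore
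\begin{equation}\label{eq:gauss}
2^{-k}\sum_{S\subset\{1,\dots,k\}}\ \sum_{a\in L}(-1)^{\Arf q_S+q_S(a_S)},
\end{equation}
where the subscript $S$ refers to the direct sum over $i\in S$.

The projection of $L$ to $H_S$ is $I^\perp$, where $I=L\cap H_S$, and $q_S$ vanishes on $I$. The sum of $(-1)^{q_S}$ over a coset of $I$ outside $I^\perp$ is zero. Hence
\[
\sum_{x\in I^\perp}(-1)^{q_S(x)}=\sum_{x\in H_S}(-1)^{q_S(x)}=(-1)^{\Arf q_S}|H_S|^{1/2}.
\]
Every inner sum in \eqref{eq:gauss} is thus positive, which proves the claim.

We now embed the level sets of $\tau$ in $\R^4$, maintaining the following property: their components are unknotted and lie in disjoint balls, and their Rokhlin forms equal $q$. (For a standard surface in $\R^3\subset\R^4$, the Rokhlin form is the one induced by the spin structure of $\R^3$.) At the minimum we start with a round sphere.

At a critical point of index $1$ we attach a standard handle. The two forms agree on the old classes and on the belt circle. If they differ on the new longitude, we change the identification by a full twist of the handle, which corrects that value.

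At a critical point of index $2$ the attaching circle $\alpha$ has $q(\alpha)=0$. If it separates, both sides have Arf invariant zero. By the classification of quadratic forms, some orientation preserving diffeomorphism of the surface preserves $q$ and takes $\alpha$ to a standard compressing circle. Hirose's theorem \cite{Hirose} states that an orientation preserving diffeomorphism of an unknotted closed orientable surface in $S^4$ extends to $S^4$ if and only if it preserves the Rokhlin form. The extension can be taken to be the identity near a point off the surface, and hence to be supported in the ball of our component. We may therefore perform the standard compression along $\alpha$. It produces one unknotted surface, or two in disjoint balls, again with Rokhlin forms equal to $q$.

The traces of these moves give an embedding $M\to\R^4\times\R$ with height $\tau$. Corollary \ref{co:main} is proved.

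\end{document}
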